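\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newtheorem{cont}{cont}[subsection]
\newtheorem{thm}[cont]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[cont]{Proposition}
\newtheorem{lemma}[cont]{Lemma}
\newtheorem{cor}[cont]{Corollary}
\newtheorem{dfn}[cont]{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}[cont]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sHom}{\mathcal{H}om}
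\newcommand{\Mod}{\mathfrak{M}}
\newcommand{\arr}{\longrightarrow}
\DeclareMathOperator{\Hl}{H}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Stable Ulrich sheaves in positive characteristic]{LARGE FAMILIES OF STABLE ULRICH SHEAVES IN POSITIVE CHARACTERISTIC}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent Let $X\subseteq\PP^N_k$ be a normal variety of sectional genus at least two over an algebraically closed field of positive characteristic. If $X$ has a maximal Cohen--Macaulay sheaf, for instance if it is smooth, we construct families of stable Ulrich sheaves on $X$ of arbitrarily large rank $r$ and of dimension at least $cr^2$, with $c>0$. This order of growth is the largest possible. It follows from the construction that $X$ is strictly Ulrich wild, as conjectured by Faenzi and Pons-Llopis.
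\end{abstract}

\maketitle

\section{Introduction}

Let $X\subseteq\PP^N_k$ be a variety of dimension $n$ over an algebraically closed field. A locally Cohen--Macaulay sheaf $\cE$ on $X$ is \emph{arithmetically Cohen--Macaulay} (\emph{ACM}) if no twist of it has intermediate cohomology. The ACM sheaves with the largest possible number of generators are the \emph{Ulrich sheaves}, for which $\cE(-1),\dots,\cE(-n)$ have no cohomology at all.

The complexity of $X$ can be measured by the size of its families of ACM sheaves. On projective spaces and smooth quadrics there are finitely many indecomposable ones up to twist, by the theorems of Horrocks and Kn\"orrer, and all ACM varieties with this property are listed in \cite{EH}. At the opposite end, on a smooth curve of genus $g\geq 2$ the stable Ulrich bundles of rank $r$ depend on $(g-1)r^2+1$ parameters. Casanellas and Hartshorne \cite{CH} found the same quadratic growth on cubic surfaces. Pons-Llopis and Tonini \cite{PT} constructed unbounded families of simple, strictly semistable ACM bundles on the del Pezzo surfaces of degree at most six. Stable families were then obtained on all del Pezzo surfaces \cite{CKM} and on other special classes, such as K3 surfaces \cite{Fa}.

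The most general result in this direction is due to Faenzi and Pons-Llopis \cite{FP}: outside a short list, every reduced ACM scheme is of wild representation type. Their sheaves are syzygies of sheaves on a linear section, and in general they are neither simple nor Ulrich. They conjectured that every variety of dimension at least two and not of minimal degree, ACM or not, is \emph{strictly Ulrich wild} \cite[Conjecture 1]{FP}. This contains the question, asked in \cite{ESW}, whether Ulrich sheaves always exist. Over the complex numbers both statements are false: Anghel found smooth surfaces without Ulrich bundles \cite{An1} and even without ACM bundles \cite{An2}. In positive characteristic, on the other hand, Pine \cite{Pi} proved that every smooth surface has an Ulrich bundle.

In this paper we show that in positive characteristic the behaviour of curves of genus at least two persists in every dimension and for every embedding. Write $\Mod(r)$ for the moduli space of stable Ulrich sheaves of rank $r$. Our main result is the following (see Theorem \ref{main} and Corollary \ref{wild}):

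\begin{thm*}
Let $X\subseteq\PP^N_k$ be a normal variety of dimension $n\geq2$ and sectional genus $g\geq 2$ over an algebraically closed field of positive characteristic. Assume that $X$ has a maximal Cohen--Macaulay sheaf. Then there is $c>0$ such that for every large $R$ there is a rank $r$ with
$$cR\leq r\leq R\qquad\text{and}\qquad \dim\Mod(r)\geq c\,r^2 .$$
Moreover, $X$ is strictly Ulrich wild.
\end{thm*}

The assumption on maximal Cohen--Macaulay sheaves is necessary, and it holds for all smooth varieties and all normal surfaces. The exponent $2$ is optimal, see (\ref{upper}). The theorem says nothing about sectional genus one, and our constants are not effective.

The proof starts from one Ulrich sheaf, which we obtain from a general map between two sheaves and a Frobenius direct image. To it we apply a functor $\Phi$ built from Frobenius and the cover $(\PP^1)^n\to\PP^n$. The values of $\Phi$ have many unobstructed deformations, while on certain curve sections they have very few Jordan--H\"older factors. Comparing the two numbers produces the stable families. Several ingredients are borrowed. The line bundles on $(\PP^1)^n$ are those of Eisenbud and Schreyer \cite{ES}. Frobenius direct images are a classical source of Cohen--Macaulay modules, and Ma \cite{Ma} used them to construct asymptotically Ulrich modules. The passage from sheaves to spaces of matrices follows \'Alvarez-C\'onsul and King \cite{AK}. On curves we rely on a theorem of Sun \cite{Sun}.

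The paper is arranged as follows. Section two collects background on Ulrich sheaves, spaces of matrices and the Frobenius morphism. In section three we produce a first Ulrich sheaf. In section four we study $\Phi$ and estimate the extension classes that it creates. The last section turns these estimates into families of stable sheaves.

\section{Preliminaries}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $X\subseteq\PP^N_k$ is a normal integral variety of dimension $n\geq2$ and degree $d$. A general curve section of $X$ is smooth, connected and contained in the smooth locus; its genus $g$ is the \emph{sectional genus}. A coherent sheaf is \emph{maximal Cohen--Macaulay} if it has depth $n$ at every closed point. We write $\Hl^\bullet$ for total cohomology and $\h^\bullet$ for its dimension. The rank of a map of sheaves is its generic rank.

For $q=p^e$, the $e$-th power of the absolute Frobenius of any scheme is denoted by $F_q$. It induces semilinear maps on cohomology. Since $k$ is perfect, this does not affect any count of dimensions.

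\subsection{Ulrich sheaves and their moduli}

\begin{dfn}
A coherent sheaf $\cE$ on $X$ is \emph{Ulrich} if $\Hl^\bullet(\cE(-i))=0$ for $1\leq i\leq n$.
\end{dfn}

Let $\pi:X\to\PP^n$ be a finite linear projection. Then $\cE$ is Ulrich if and only if $\pi_*\cE$ is a trivial bundle (cfr. \cite[Proposition 2.1]{ESW}). We recall some standard consequences.

\begin{rem}\label{basic}
(i) A nonzero Ulrich sheaf is maximal Cohen--Macaulay, globally generated, and locally free on the smooth locus. By duality for $\pi$, the sheaf $\sHom(\cE,\omega_X(n+1))$ is Ulrich too.

(ii) Ulrich sheaves are semistable and form an abelian category of finite length, closed under extensions. Its simple objects are the slope stable Ulrich sheaves, because a saturated subsheaf of degree zero of a trivial bundle is a trivial summand. We write $\len$ for the length, and we call the Jordan--H\"older factors simply \emph{factors}. Note that $\dim\Hom(\cE,\cE')\leq\len\cE\cdot\len\cE'$.

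(iii) The restriction of an Ulrich sheaf to a curve section is Ulrich.

(iv) Let $\cE^\bullet$ be a bounded complex of coherent sheaves whose twists by $-1,\dots,-n$ have no hypercohomology. By Beilinson's theorem $\pi_*\cE^\bullet$ is a sum of shifts of $\OO_{\PP^n}$. So the cohomology sheaves of $\cE^\bullet$ are Ulrich.
\end{rem}

We use the usual description by a generalized Clifford algebra (cfr. \cite{BH} for hypersurfaces). Choose coordinates $x_0,\dots,x_n,y_1,\dots,y_{N-n}$ with $\pi=(x_0:\dots:x_n)$. On $\pi_*\cE=\Hl^0(\cE)\otimes\OO_{\PP^n}$ each $y_l$ acts as $\sum_i x_iT_{li}$, with $T_{li}\in\End \Hl^0(\cE)$. Let $\Lambda$ be the algebra generated by symbols $T_{li}$, with the relations saying that the expressions $\sum_i x_iT_{li}$ commute and satisfy the equations of $X$ identically in $x$. Then $\Hl^0$ is an exact equivalence from Ulrich sheaves to finite dimensional $\Lambda$-modules, compatible with flat families.

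\begin{thm}[cfr. \cite{Ar}, \cite{Do}]\label{donkin}
The points of the quotient of the space of $s$-tuples of square matrices by simultaneous conjugation correspond to the isomorphism classes of semisimple tuples, each tuple being sent to its semisimplification. The ring of invariants is generated by the coefficients of the characteristic polynomials of words in the matrices.
\end{thm}

Hence the direct sums of stable Ulrich sheaves of total rank $r$ are the points of an affine scheme $\Mod^{ss}(r)$ of finite type, and the stable ones form an open subset $\Mod(r)$. Since $\h^0(\cE)=dr$,
\begin{equation}\label{upper}
\dim\Mod(r)\leq (N-n)(n+1)d^2\,r^2 .
\end{equation}

\subsection{Spaces of matrices and Frobenius on curves}

We need two more known results.

\begin{thm}[cfr. \cite{DM}]\label{ncrank}
Let $U,U'$ be vector spaces of the same finite dimension, and let $B\subseteq\Hom(U,U')$ be a linear subspace such that $\dim B\cdot S\geq\dim S$ for every subspace $S\subseteq U$. Then $B\otimes\End(k^m)$ contains an isomorphism for all large $m$.
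\end{thm}

\begin{thm}[cfr. {\cite[Lemma 2.1, Theorem 2.2]{Sun}}]\label{sun}
Let $C$ be a smooth projective curve of genus at least two and let $\cG$ be a stable bundle on it. Then $F_{q*}\cG$ is stable, and $F_q^*F_{q*}\cG$ has a filtration with quotients $\cG\otimes\omega_C^{i}$, $0\leq i<q$.
\end{thm}

The reference treats $q=p$, and the general case follows by iteration. On $C$ the right adjoint of $F_{q*}$ is the exact functor $F_q^!=F_q^*(-)\otimes\omega_C^{1-q}$. Therefore
\begin{equation}\label{shriek}
F_q^!F_{q*}\cG\ \text{ has a filtration with quotients }\ \cG\otimes\omega_C^{-i},\quad 0\leq i<q .
\end{equation}

\section{A first Ulrich sheaf}

The aim of this section is Theorem \ref{existence}. The genus plays no role in it.

\subsection{The symmetric cover}

Let $Y=(\PP^1)^n$ and let $\rho:Y\to\PP^n=|\OO_{\PP^1}(n)|$ be the sum of divisors. It is finite and flat of degree $n!$, and $\rho^*\OO(1)=\OO(1,\dots,1)$. If $\tau=(\tau_2,\dots,\tau_n)$ consists of distinct points, $\rho$ maps $\PP^1\times\{\tau\}$ isomorphically onto a line $\ell_\tau$.

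We call a finite map $\pi:X\to\PP^n$ \emph{good} if, for general $\tau$, the scheme $C_\tau=\pi^{-1}(\ell_\tau)$ is a smooth connected curve in the smooth locus of $X$. By Bertini's theorem, $n+1$ general forms of any given degree define a good map. We put $X'=X\times_{\PP^n}Y$ and denote the two projections again by $\rho:X'\to X$ and $\pi:X'\to Y$. Pull-backs to $X'$ are omitted from the notation.

\begin{lemma}\label{integral}
If $\pi$ is good, then $X'$ is integral.
\end{lemma}
\begin{proof}
Since $X'$ is finite and flat over $X$, it has no embedded points and each component maps onto $Y$. For general $\tau$ the preimage of $\PP^1\times\{\tau\}$ is a copy of $C_\tau$, so every component contains it. This smooth curve is cut out by $n-1$ equations, so $X'$ is smooth along it. Hence there is only one component, and it is reduced.
\end{proof}

\subsection{Expansion of subspaces}

In this subsection intervals are intervals of integers. Let $l\in\ZZ_{>0}^n$. Two boxes $I=\prod I_j$ and $I'=\prod I'_j$ in $\ZZ^n$ form a \emph{pair of step $l$} if for each $j$ there is $u_j\geq1$ with
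$$I_j=[0,u_j),\ I'_j=[0,u_j+l_j)\qquad\text{or}\qquad I_j=[-u_j-l_j,0),\ I'_j=[-u_j,0).$$
For $\Sigma\subseteq I$ put $\Sigma^+=(\Sigma+\prod[0,l_j])\cap I'$.

\begin{lemma}\label{boxes}
If $\Sigma$ has density $\mu$ in $I$, then $\Sigma^+$ has density at least $\mu+\gamma\mu(1-\mu)$ in $I'$, where $\gamma=\frac1n\min_j\frac{l_j}{u_j+l_j}$.
\end{lemma}
\begin{proof}
Let first $n=1$, and let $\mu'$ be the density of $\Sigma^+$. In the first case, if $\Sigma\neq\emptyset$, then $|\Sigma^+|\geq|\Sigma|+l$, so $\mu'\geq\mu+\gamma(1-\mu)$. In the second case, if $\Theta=I'\setminus\Sigma^+$ is not empty, then $\Theta-[0,l]$ has at least $|\Theta|+l$ elements and lies in $I\setminus\Sigma$, so $\mu'\geq\mu(1+l/u)$. The claim follows for $n=1$.

In general $\Sigma^+$ is obtained by operating in one direction at a time, in any order, and no step lowers the density. Let $v_j$ be the mean of $\mu_\ell(1-\mu_\ell)$ over the lines $\ell$ of $I$ in direction $j$, where $\mu_\ell$ is the density of $\Sigma$ on $\ell$. Starting with direction $j$ we gain at least $n\gamma v_j$. By subadditivity of the variance on a product space, $\sum_jv_j\geq\mu(1-\mu)$.
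\end{proof}

Let $P_0$ and $P_1$ be spanned by the Laurent monomials in $t_1,\dots,t_n$ with exponents in $I$ and in $I'$. For $c\in\prod[0,l_j]$, multiply by $t^c$ and discard the monomials outside $I'$. These maps $P_0\to P_1$ make $P=(P_0,P_1)$ a representation of a Kronecker quiver. For any representation $S=(S_0,S_1)$ put
$$\theta(S)=\dim S_1\dim P_0-\dim S_0\dim P_1 .$$

\begin{lemma}\label{rigid}
Let $W$ be a finite dimensional vector space and $S\subseteq P\otimes W$ a subrepresentation with $\dim S>(\dim P)^3\,\theta(S)$. Then $S\supseteq P\otimes s$ for some $0\neq s\in W$.
\end{lemma}
\begin{proof}
By Lemma \ref{boxes}, $\theta\geq1$ on the subrepresentations of $P$ other than $0$ and $P$. In particular $\End(P)=k$. An ordered basis of $W$ filters $S$ with quotients contained in $P$, and at most $\theta(S)$ of them differ from $0$ and $P$. Let $J$ index the nonzero quotients. The projection $S\to P^J$ is injective, and its cokernel $Z$ has dimension at most $\theta(S)\dim P$. Thus
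$$|J|\geq\dim S/\dim P>\theta(S)(\dim P)^2\geq\dim\Hom(P,Z).$$
So some nonzero map $P\to P^J$ factors through $S$. Finally, every map $P\to P\otimes W$ is given by a vector of $W$.
\end{proof}

\begin{prop}\label{expansion}
Let $\pi$ be good and let $\cN$ be a torsion free sheaf on $X'$ with $\pi_*\cN=\bigoplus_{i=1}^{\delta}\OO_Y(c_i,\dots,c_i)$. Let $a,b\in\ZZ^n$ satisfy $a_j<b_j$ and $a_jb_j>0$ for all $j$. For a power $z$ of $p$ put
$$U_0=\Hl^\bullet(\cN(za)),\qquad U_1=\Hl^\bullet(\cN(zb)),\qquad V=\Hom(\cN(za),\cN(zb)).$$
If $z$ is large, every subspace $S\subseteq U_0$ satisfies
$$\frac{\dim V\cdot S}{\dim U_1}\geq\frac{\dim S}{\dim U_0}.$$
\end{prop}
\begin{proof}
Put $l=b-a$. The cohomology of $\OO_{\PP^1}(c)$ has the \v{C}ech basis $1,\dots,t^c$ if $c\geq0$, and $t^{c+1},\dots,t^{-1}$ if $c<0$. So $U_0$ and $U_1$ are subspaces of $k[t_1^{\pm1},\dots,t_n^{\pm1}]^{\delta}$, whose $i$-th components are spanned by the monomials of a pair of boxes of step $zl$. An element of $V$ acts by a matrix of polynomials of degree at most $zl_j+O(1)$ in $t_j$, followed by the projection $\pr$ onto $U_1$. The space $V$ contains the scalars $t^c$ with $c\in\prod[0,zl_j]$.

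Let $\mu'$ and $\mu$ be the left and right sides of the desired inequality. Suppose that for arbitrarily large $z$ there is $S$ with $\mu'<\mu$.

\emph{First step: $1/(4\delta)\leq\mu\leq1-1/(4\delta)$.} Order the monomials compatibly with translations. Let $\mu_i$ be the density, in the $i$-th box, of the leading monomials of $S$. Let $w_i$ and $w'_i$ be the relative dimensions of the $i$-th components of $U_0$ and $U_1$; both are $1/\delta+O(1/z)$. A translate of a leading monomial of $S$ by an element of $\prod[0,zl_j]$ is a leading monomial of $V\cdot S$ whenever it lies in $U_1$. By Lemma \ref{boxes}, with $\gamma>0$ independent of $z$,
$$\mu'-\mu\geq\gamma\sum_i w'_i\mu_i(1-\mu_i)+\sum_i(w'_i-w_i)\mu_i .$$
If $\mu<1/(4\delta)$, all $\mu_i$ are at most $1/2$, and the right side is nonnegative for large $z$. The last sum is also $\sum_i(w_i-w'_i)(1-\mu_i)$, so the case $\mu>1-1/(4\delta)$ is symmetric.

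\emph{Second step: $S$ has elements of small support.} Fix a power $K$ of $p$, to be chosen below, and put $h=z/K$. From now on the constants in $O(\cdot)$ may depend on $K$. Let $P$ be the representation attached to the pair of step $Kl$ whose first box has sides $[0,Ka_j)$ or $[Ka_j,0)$, according to the sign of $a_j$. Let $W\subseteq k[t_1,\dots,t_n]^\delta$ consist of the vectors of degree less than $h$ in each variable.

The rule $t^c\otimes s\mapsto t^{hc}s$ identifies $P_0\otimes W$ and $P_1\otimes W$ with spaces which differ from $U_0$ and $U_1$ by $O(z^{n-1})$ monomials. Let $S^\flat\subseteq P\otimes W$ be the subrepresentation generated by $S\cap(P_0\otimes W)$. Then
$$\dim S^\flat_0\geq\dim S-O(z^{n-1}),\qquad\dim S_1^\flat\leq\dim V\cdot S+O(z^{n-1}).$$
As $\mu'<\mu$, we get $\theta(S^\flat)\leq O(z^{n-1})$. By the first step $\dim S^\flat$ has order $z^n$. So Lemma \ref{rigid} gives $0\neq s\in W$ with $t^{hc}s\in S$ for every monomial $t^c$ of $P_0$.

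\emph{Third step: $V\cdot S$ is almost everything.} Fix an injection of $\cN$ into a sum of copies of $\OO_{X'}(e,\dots,e)$, for some $e$. One of its components $u$ does not kill the rational section $s$. Composing $u$ with the sections of $\cN(zl-(e,\dots,e))$ gives elements of $V$. Since $X'$ is integral and $\cN$ is torsion free, the space of untruncated products $Vs$ has dimension at least $\delta z^n\prod l_j-O(z^{n-1})$. It lies in the space $D$ of vectors of polynomials of degree at most $zl_j+h+O(1)$ in $t_j$. Its codimension in $D$ is therefore at most $C_1z^n/K+O(z^{n-1})$, with $C_1$ independent of $K$.

Let $\Gamma$ be the set of exponents $hc$, with $t^c\in P_0$, whose $j$-th coordinate is for every $j$ either a multiple of $z$ or $za_j-h$. It has at most $\prod(|a_j|+1)$ elements. The spaces $\pr(t^{\beta}D)$, $\beta\in\Gamma$, span $U_1$ up to $O(z^{n-1})$ monomials, and $\pr(t^\beta Vs)\subseteq V\cdot S$. Hence $\mu'\geq1-C_2/K-O(1/z)$, with $C_2$ independent of $K$. For $K>4\delta C_2$ this contradicts the first step.
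\end{proof}

\subsection{Existence}

\begin{thm}\label{existence}
If $X$ has a maximal Cohen--Macaulay sheaf, then it has a nonzero Ulrich sheaf.
\end{thm}
\begin{proof}
By Serre vanishing and duality, only finitely many twists of a maximal Cohen--Macaulay sheaf have intermediate cohomology. So there are a twist $\cN$ of it and a power $q_0$ of $p$ such that no $\cN(jq_0)$, $j\in\ZZ$, has any. Let $\pi$ be a good map given by forms of degree $q_0$. The bundle $\pi_*\cN$ splits by Horrocks' theorem, so Proposition \ref{expansion} applies to the pull-back of $\cN$ to $X'$.

Choose $0<\varepsilon<u<v<1$ in $\ZZ[1/p]$, and define $\beta,\alpha^1,\dots,\alpha^n\in\ZZ[1/p]^n$ by
$$\beta_j=j+v,\qquad\alpha^s_s=s+u,\qquad\alpha^s_j=j+\varepsilon\quad(j\neq s).$$
For a large power $q$ of $p$ put $\cA_s=\cN(q\alpha^s)$ and $\cB=\cN(q\beta)$. Write $\langle i\rangle$ for the twist by $\OO(-iq,\dots,-iq)$. For $1\leq i\leq n$ the cohomology of $\cA_s\langle i\rangle$ and of $\cB\langle i\rangle$ is concentrated in degree $i-1$. Consider the linear system
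$$\sum_{s=1}^n w_s\,\h^\bullet(\cA_s\langle i\rangle)=\h^\bullet(\cB\langle i\rangle),\qquad1\leq i\leq n .$$
After division by $\delta q^n$, its coefficients tend to $\prod_j|\alpha^s_j-i|$ and its right sides to $\prod_j|\beta_j-i|>0$. For $\varepsilon=0$ the limit matrix would be diagonal with positive diagonal. So if $\varepsilon$ is small and $q$ is large, there is a positive rational solution. Clearing denominators we obtain $\cA'=\bigoplus\cA_s^{m_s}$ and $\cB'=\cB^{m_0}$ with $\h^\bullet(\cA'\langle i\rangle)=\h^\bullet(\cB'\langle i\rangle)$ for $1\leq i\leq n$.

Fix $i$, and let $S\subseteq\Hl^\bullet(\cA'\langle i\rangle)$ have relative dimension $\mu$. Its projection to some summand $\Hl^\bullet(\cA_s\langle i\rangle)$ has relative dimension at least $\mu$. By Proposition \ref{expansion}, so has $\Hom(\cA',\cB')\cdot S$ in $\Hl^\bullet(\cB'\langle i\rangle)$. By Theorem \ref{ncrank}, for all large $m$ a general map $\varphi:(\cA')^m\to(\cB')^m$ induces an isomorphism on the cohomology of the twist $\langle i\rangle$. A general $\varphi$ does so for all $i$ at once.

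The map $\varphi$ is not an isomorphism, since its source and target have different slopes on $Y$. Push its cone forward by the finite map $F_{qq_0}\circ\rho$. We get a nonzero complex on $X$ to which Remark \ref{basic}(iv) applies.
\end{proof}

\section{Frobenius transforms and their extensions}

From now on $g\geq2$, the map $\pi$ is a good linear projection, and $C=C_\tau$ for a general $\tau$.

\subsection{The functor $\Phi$}

Let $q$ be a power of $p$, and consider on $Y$ the line bundles
$$\cA=\OO(nq-1,\,q-1,\,2q-1,\dots,(n-1)q-1),\qquad\cB=\OO(q-1,\,2q-1,\dots,nq-1).$$
A cyclic permutation of the factors carries one to the other. We use it to identify $\rho_*\cA$ and $\rho_*\cB$ with a single bundle $\cU$ on $\PP^n$. By the K\"unneth formula $\Hl^\bullet(\cU(-iq))=0$ for $1\leq i\leq n$. Let $\psi=F_q\circ\rho:X'\to X$, a finite map of degree $n!\,q^n$.

\begin{dfn}
For a coherent sheaf $\cE$ on $X$ we put
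$$\Phi_q(\cE)=F_{q*}(\cE\otimes\pi^*\cU)=\psi_*(\cE\otimes\cA)=\psi_*(\cE\otimes\cB).$$
\end{dfn}

This functor is exact and multiplies ranks by $n!\,q^n$. By the projection formula it preserves Ulrich sheaves.

\begin{lemma}\label{restriction}
Let $\cE$ be Ulrich. The factors of $\Phi_q(\cE)|_C$ are the bundles $F_{q*}(\cG(q-1))$, where $\cG$ runs through the factors of $\cE|_C$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_\tau$. The scheme $\rho^{-1}(\ell)$ is defined by the equations $\prod_j(t_j-\tau_i)=0$, $2\leq i\leq n$. It is a reduced nodal union of $n!$ lines: on each of them one coordinate is free, and the others are the $\tau_i$ in some order. Lines of the same direction are disjoint, and each line meets exactly one line of every other direction. Ordering the lines by direction, we filter $\OO_{\rho^{-1}(\ell)}$ with quotients $\OO_\lambda(1-j)$, where $\lambda$ is a line of direction $j$.

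The normal bundle of $\lambda$ is trivial, so $F_q^*(\OO_\lambda(1-j))$ is filtered by copies of $\OO_\lambda((1-j)q)$. The degree of $\cB$ on $\lambda$ is $jq-1$. It follows that $\cU\otimes F_q^*\OO_\ell=\rho_*(\cB\otimes F_q^*\OO_{\rho^{-1}(\ell)})$ is filtered by copies of $\OO_\ell(q-1)$. As $\cE$ is flat over $\PP^n$, the sheaf
$$\Phi_q(\cE)|_C=F_{q*}\bigl(\cE\otimes\pi^*(\cU\otimes F_q^*\OO_\ell)\bigr)$$
is filtered by copies of $F_{q*}(\cE|_C(q-1))$. We conclude by Theorem \ref{sun}.
\end{proof}

\subsection{Extensions on the curve}

The next lemma shows that many extension classes survive composition with arbitrary maps on both sides.

\begin{lemma}\label{curve}
Let $q_1\geq3$ be a power of $p$. Let $\mathbf G$ and $\mathbf G'$ be disjoint sets of isomorphism classes of stable bundles on $C$, all of the same slope and all direct images under $F_{q_1}$. Assume that the members of $\mathbf G'$ have rank at most $s$. Let $\cS$ be a bundle filtered by members of $\mathbf G$, and let $\cR$ be a bundle filtered by bundles $\cG'\otimes\omega_C^{-i}$ with $\cG'\in\mathbf G'$ and $i\geq0$. Then for any maps of bundles $\alpha:\cS\to\cV$ and $\beta:\cV'\to\cR$, the induced map
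$$\Ext^1(\cV,\cV')\arr\Ext^1(\cS,\cR)$$
has rank at least $\rk\alpha\cdot\rk\beta/s$.
\end{lemma}
\begin{proof}
Write $\omega=\omega_C$ and $F=F_{q_1}$, and let $\eta$ be the generic point.

\emph{First step.} We claim that for $\cG'\in\mathbf G'$ and $0\neq v\in\cG'_\eta$, the vectors $\phi(v)$ with $\phi\in\Hom(\cG',\cS\otimes\omega)$ span $(\cS\otimes\omega)_\eta$.

For $\cG\in\mathbf G$ we have $\Ext^1(\cG',\cG\otimes\omega)=\Hom(\cG,\cG')^*=0$, so we may assume $\cS=\cG$. Write $\cG=F_*\cG_1$ and $\cG'=F_*\cG_1'$. The bundles $\cG_1$ and $\cG'_1$ are stable of the same slope. There is a natural map
$$\cN:=F_*\sHom(\cG_1',\cG_1\otimes\omega^{q_1})\arr\sHom(\cG',\cG\otimes\omega).$$
For $x\in C$, the group $\Hl^1(\cN(-x))$ is dual to $\Hom(\cG_1\otimes\omega^{q_1-1},\cG_1'(q_1x))$. It vanishes because $(q_1-1)(2g-2)>q_1$. So $\cN$ is globally generated. Its generic fibre consists of all linear maps $(\cG'_1)_\eta\to(\cG_1\otimes\omega^{q_1})_\eta$, and these send $v$ to any prescribed vector. The claim follows.

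\emph{Second step.} Let $(\cR_j)$ be the given filtration of $\cR$. There is no nonzero map from $\cS$ to any of its quotients. Hence $\Ext^1(\cS,\cR)$ is filtered by the subspaces $\Ext^1(\cS,\cR_j)$, with quotients $\Ext^1(\cS,\cR_j/\cR_{j-1})$. Put $\cV'_j=\beta^{-1}(\cR_j)$. For at least $\rk\beta/s$ indices $j$, the induced map
$$\beta_j:\cV'_j\arr\cR_j/\cR_{j-1}=\cG'\otimes\omega^{-i}$$
is nonzero. It suffices to show that for each of them $\Ext^1(\cV,\cV'_j)\to\Ext^1(\cS,\cG'\otimes\omega^{-i})$ has rank at least $\rk\alpha$. The Serre dual of this map is
$$\Hom(\cG'\otimes\omega^{-i},\cS\otimes\omega)\arr\Hom(\cV'_j,\cV\otimes\omega),\qquad\phi\longmapsto\alpha\phi\beta_j .$$
Embed $\cG'\otimes\omega^{-i}$ in $\cG'$ by a section of $\omega^i$, and choose $w\in(\cV'_j)_\eta$ with $\beta_j(w)\neq0$. By the first step the vectors $\alpha\phi\beta_j(w)$ span a space of dimension $\rk\alpha$ over $k(C)$. So at least $\rk\alpha$ of the maps $\alpha\phi\beta_j$ are linearly independent over $k$.
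\end{proof}

\subsection{Unobstructed extension classes}\label{classes}

Fix an integer $t\geq0$ and an injection $\omega_X(n+1)\to\OO_X(t)$. By Remark \ref{basic}(i), \emph{every} Ulrich sheaf embeds in a sum of copies of $\OO_X(t)$. Fix a power $q\geq t+2$ of $p$, and put $\Phi=\Phi_q$, $F=F_q$ and $\nu=\deg\psi=n!\,q^n$.

Assume that $X$ has an Ulrich sheaf $\cE_0$ of rank $r_0>0$. Choose powers $q_1,q_2$ of $p$ with
\begin{equation}\label{choice}
q_1\geq32\,\nu^2r_0,\qquad q_2>r_0q_1 .
\end{equation}
Let $m$ be a positive multiple of $r_0\,n!\,q_2^{n-1}$. For $i=1,2$ let $\cE_i$ be the direct sum of copies of $\Phi_{q_i}(\cE_0)$ which has rank $mq_i$. Put
$$\cM_i=\Phi(\cE_i\oplus\cE_i),\qquad\cM=\cM_1\oplus\cM_2,\qquad\text{so that}\quad\rk\cM_i=2\nu mq_i .$$
By Lemma \ref{restriction}, the factors of $\cE_i|_C$ are direct images under $F_{q_1}$ with ranks in $[q_i,r_0q_i]$, and the factors of $\cM_i|_C$ have ranks in $[qq_i,r_0qq_i]$. So $\cM_1$ and $\cM_2$ have no common factor. Every Ulrich subsheaf or quotient $\cQ$ of $\cM$ therefore decomposes as $\cQ_1\oplus\cQ_2$, and
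\begin{equation}\label{length}
\len\cQ_i\leq\rk\cQ_i/q_i,\qquad\len\cM_i\leq2\nu m .
\end{equation}

The Koszul complex of $x_0,x_1$ gives maps with zero composition
\begin{equation}\label{koszul}
\cE_i(-1)\arr\cE_i\oplus\cE_i\arr\cE_i(1),
\end{equation}
which form a short exact sequence on $C$. For $i\neq j$ let $\Xi_{ij}$ be the image of
$$\Ext^1_{X'}\bigl(\cE_i(1)\otimes\cA,\ \cE_j(-1)\otimes\cB\bigr)\xrightarrow{\ \psi_*\ }\Ext^1_X\bigl(\Phi(\cE_i(1)),\Phi(\cE_j(-1))\bigr)\arr\Ext^1_X(\cM_i,\cM_j),$$
where the second map is induced by (\ref{koszul}). Put $\Xi=\Xi_{12}\oplus\Xi_{21}\subseteq\Ext^1(\cM,\cM)$.

\begin{lemma}\label{family}
There is a flat family of Ulrich sheaves over a neighbourhood of $0$ in $\Xi$, with central fibre $\cM$, whose Kodaira--Spencer map at $0$ is the inclusion.
\end{lemma}
\begin{proof}
Let $\cM'=\bigoplus_i\Phi(\cE_i(-1))\subseteq\cM$ and $\cM''=\cM/\cM'$. The universal extension is a flat family over the affine space $\Ext^1(\cM'',\cM')$. At the class of $\cM$ its Kodaira--Spencer map is, up to sign, the natural map to $\Ext^1(\cM,\cM)$. The image of this map contains $\Xi$, because $\cM\to\bigoplus_i\Phi(\cE_i(1))$ factors through $\cM''$. Restrict the family to a suitable affine subspace, and recall that being Ulrich is an open condition.
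\end{proof}

For an Ulrich subsheaf $\cP$ and an Ulrich quotient $\cQ$ of $\cM$, let $\kappa(\cP,\cQ)$ be the rank of the natural map $\Xi\to\Ext^1(\cP,\cQ)$. The following estimate is the heart of the paper.

\begin{prop}\label{estimate}
For all such $\cP$ and $\cQ$,
$$\kappa(\cP,\cQ)\ \geq\ \frac1{4\nu r_0}\sum_{i\neq j}\bigl(2mq_i-\rk(\cM_i/\cP_i)\bigr)\frac{\rk\cQ_j}{q_j}.$$
\end{prop}
\begin{proof}
We choose $\tau$ general with respect to $\cP$ and $\cQ$, and we detect the classes on $C$.

\emph{First step: a subsheaf of $(\psi_*\cV)|_C$.} Identify $C$ with the preimage $C'\subseteq X'$ of $\PP^1\times\{\tau\}$, so that $\psi$ restricts to $F$ on it. The scheme $\Gamma=\psi^{-1}(C)$ is the flat pull-back of a complete intersection of $n-1$ divisors of type $(q,\dots,q)$ in $Y$. By adjunction on $Y$, the annihilator of the ideal of $C'$ in $\OO_\Gamma$ is
$$\sHom(\OO_{C'},\OO_\Gamma)\cong\OO_C(-(n-1)q).$$
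For a sheaf $\cV$ on $X'$ which is locally free near $\Gamma$ put $\cV^\circ=\cV|_{C'}(-(n-1)q)$. We obtain an injection, natural in $\cV$,
$$\iota:F_*\cV^\circ\arr(\psi_*\cV)|_C .$$
Let $\cG$ be an Ulrich sheaf. Over the smooth locus of $X$ the map $\psi$ is finite, flat and Gorenstein, so $\psi^!\cG$ is locally free there. By base change and transitivity of duality, $(\psi^!\cG)^\circ=F^!(\cG|_C)$. If a map $\psi_*\cV\to\cG$ has adjoint $b:\cV\to\psi^!\cG$, then its composition with $\iota$ has adjoint $b^\circ:\cV^\circ\to F^!(\cG|_C)$.

\emph{Second step: ranks of the adjoint maps.} Let $\cE$ be one of the $\cE_i$, and let $\cG$ be one of the quotients $\cM_i/\cP_i$ or $\cQ_i$ of $\Phi(\cE\oplus\cE)$. The two descriptions of $\Phi$ give adjoint maps
$$b_\cA:(\cE\oplus\cE)\otimes\cA\arr\psi^!\cG,\qquad b_\cB:(\cE\oplus\cE)\otimes\cB\arr\psi^!\cG .$$
Let $\cS\subseteq(\cE\oplus\cE)|_C(q-1)$ be the kernel of $b_\cA^\circ$, and let $\mu$ be the slope of $\cE|_C(q-1)$. We claim:
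\begin{enumerate}
\item[(a)] $\cS$ is zero or semistable of slope $\mu$, and the map $\cS\to\cE|_C(q)$ given by (\ref{koszul}) has rank at least $(2\rk\cE-\rk\cG)/2$;
\item[(b)] the restriction of $b^\circ_\cB$ to $(\cE(-1)\otimes\cB)^\circ$ has rank at least $\rk\cG/(2\nu)$.
\end{enumerate}

By Lemma \ref{restriction} and (\ref{shriek}), $F^!(\cG|_C)$ is filtered by bundles $\cG'(q-1)\otimes\omega_C^{-e}$, with $\cG'$ a factor of $\cE|_C$ and $e\geq0$. So its subsheaves have slope at most $\mu$. The source of $b^\circ_\cA$ is semistable of slope $\mu$. Hence so are its kernel $\cS$ and its image $\mathcal I$, when they are nonzero. Also $\rk\cS\geq2\rk\cE-\rk\cG$. By (\ref{koszul}), $\cS$ is an extension of a subsheaf of $\cE|_C(q)$, of slope at most $\mu+d$, by a subsheaf of $\cE|_C(q-2)$, of slope at most $\mu-d$. So the former has at least half the rank of $\cS$. This proves (a).

Dually, let $\mathcal J\subseteq\mathcal I$ be the image of $\cE|_C(q-2)$. Then $\deg\mathcal J\geq(\mu-d)\rk\mathcal J$. As $\mathcal I/\mathcal J$ is a quotient of $\cE|_C(q)$, its degree is at least $(\mu+d)\rk(\mathcal I/\mathcal J)$. So $\rk\mathcal J\geq\rk\mathcal I/2$. Since $X'$ is integral and $\tau$ is general, $\rk\mathcal I$ and $\rk\mathcal J$ are the ranks on $X'$ of $b_\cA$ and of its restriction to $\cE(-1)\otimes\cA$. The surjection onto $\cG$ factors through the direct image of the image of $b_\cA$, so $\rk\mathcal I\geq\rk\cG/\nu$. Finally, the cyclic permutation is an automorphism of $X'$ over $X$ which carries $b_\cA$ to $b_\cB$. This proves (b).

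\emph{Third step: conclusion.} Fix $i\neq j$. Let $\cS$ be the kernel attached to the quotient $\cM_i/\cP_i$, and put
$$\cV=(\cE_i(1)\otimes\cA)^\circ=\cE_i|_C(q),\qquad\cV'=(\cE_j(-1)\otimes\cB)^\circ,\qquad\cR=F^!(\cQ_j|_C).$$
Let $\alpha:\cS\to\cV$ be the map in (a), and let $\beta:\cV'\to\cR$ be the map in (b) for the quotient $\cQ_j$. By the definition of $\cS$, the map $\iota$ sends $F_*\cS$ into $\cP_i|_C$. So we have a map
$$\Ext^1_X(\cP_i,\cQ_j)\arr\Ext^1_C(F_*\cS,\cQ_j|_C)=\Ext^1_C(\cS,\cR).$$
By the naturality of $\iota$, it sends the class induced by $\xi\in\Ext^1_{X'}(\cE_i(1)\otimes\cA,\cE_j(-1)\otimes\cB)$ to $\beta\circ\xi^\circ\circ\alpha$. Here $\xi^\circ\in\Ext^1_C(\cV,\cV')$ is the twisted restriction of $\xi$ to $C'$.

The map $\xi\mapsto\xi^\circ$ is surjective. To see this, embed $\cE_i$ in a sum of copies of $\OO_X(t)$. The embedding remains injective on $C$, so it induces a surjection on $\Ext^1_C(-,\cV')$, and we may replace $\cE_i$ by $\OO_X(t)$. As $\pi_*\cE_j$ is trivial, the map is then a sum of copies of the restriction
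$$\Hl^1\bigl(Y,\OO(-(n-1)q-t-2,\ q-t-2,\dots,q-t-2)\bigr)\arr\Hl^1\bigl(\PP^1,\OO(-(n-1)q-t-2)\bigr).$$
This is onto because $q\geq t+2$.

After a twist by $\OO_C(1-q)$, we can apply Lemma \ref{curve} with $\mathbf G$ and $\mathbf G'$ the sets of factors of $\cE_i|_C$ and $\cE_j|_C$, and with $s=r_0q_j$. It shows that $\Xi_{ij}\to\Ext^1(\cP_i,\cQ_j)$ has rank at least $\rk\alpha\cdot\rk\beta/(r_0q_j)$. Now use (a) and (b), and add the two contributions.
\end{proof}

\section{Stable Ulrich sheaves of high rank}

Extensions alone do not move a point of $\Mod^{ss}(r)$. We first give a criterion ensuring that a family does move it, and then apply the criterion to Lemma \ref{family}.

\subsection{From extension classes to moduli}

\begin{prop}\label{criterion}
Let $\cM=\cM_1\oplus\cM_2\neq0$ be a sum of two Ulrich sheaves without common factors. Let $\Xi\subseteq\Ext^1(\cM_1,\cM_2)\oplus\Ext^1(\cM_2,\cM_1)$ be a linear subspace for which the conclusion of Lemma \ref{family} holds. Then there is an exact sequence of Ulrich sheaves $0\to\cP\to\cM\to\cQ\to0$, with $\cQ\neq0$, such that
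\begin{enumerate}
\item[(i)] $\kappa(\cP,\cQ)\leq\len\cP\cdot\len\cQ$;
\item[(ii)] $\dim\Mod^{ss}(\rk\cM)\geq\kappa(\cM,\cQ)-\len\cM\cdot\len\cQ$.
\end{enumerate}
\end{prop}
\begin{proof}
We regard Ulrich sheaves as $\Lambda$-modules. Near $0\in\Xi$ the family is given by representations $\sigma_\xi$ of $\Lambda$ on the space $\Hl^0(\cM)$, with expansion
$$\sigma_\xi=\sigma_0+\partial_\xi+(\text{terms of order at least two in }\xi).$$
Here $\partial_\xi$ is linear in $\xi$ and is a derivation representing the class $\xi$. Let $I=\ker\sigma_0$. This ideal has finite codimension in a finitely generated algebra, so it has finitely many generators $u_1,\dots,u_s$. The restriction of $\partial_\xi$ to $I$ is a map of bimodules. We replace $\sigma_\xi$ by the tuple of matrices
$$\mathbf T(\xi)=\bigl(\sigma_0(T_{li});\ \partial_\xi(u_1),\dots,\partial_\xi(u_s)\bigr).$$

\emph{First step.} Let $D$ be the dimension of the set of semisimplifications of the tuples $\mathbf T(\xi)$, $\xi\in\Xi$. We claim that $\dim\Mod^{ss}(\rk\cM)\geq D$.

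By Theorem \ref{donkin} there are $D$ algebraically independent polynomials in $\xi$, each a coefficient of the characteristic polynomial of a word in $\mathbf T(\xi)$. They are homogeneous. Evaluate the same words in $\sigma_\xi(T_{li})$ and $\sigma_\xi(u_1),\dots,\sigma_\xi(u_s)$. Since $\sigma_0$ kills the $u_j$, we obtain functions pulled back from $\Mod^{ss}(\rk\cM)$ whose lowest order terms at $0$ are the given polynomials. These functions are then algebraically independent too.

\emph{Second step.} Let $\cP$ be any submodule and $\cQ$ any quotient of $\cM$. We claim that $\xi$ maps to zero in $\Ext^1(\cP,\cQ)$ if and only if $\partial_\xi(I)$ maps $\cP$ to zero in $\cQ$.

The second condition says that $I$ kills the induced extension of $\cP$ by $\cQ$, so it follows from the first. Conversely, $\Lambda/I$ is the product of the images of $\Lambda$ in $\End\Hl^0(\cM_1)$ and $\End\Hl^0(\cM_2)$, because $\cM_1$ and $\cM_2$ have no common factor. So an extension killed by $I$ has no component in $\Ext^1(\cP_i,\cQ_j)$ for $i\neq j$. Its other components vanish by the assumption on $\Xi$.

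\emph{Third step.} Let $\mathrm{Gr}$ be the scheme of submodules of $\cM$. Let $Z\subseteq\Xi\times\mathrm{Gr}$ be the constructible set of pairs $(\xi,\cP)$ such that $\mathbf T(\xi)$ preserves $\cP$ and induces a simple tuple on $\cQ=\cM/\cP$. It maps onto $\Xi$. So there is $\cP$ whose fibre $Z_\cP$ is not empty and satisfies
$$\dim\Xi-\dim Z_\cP\leq\dim_\cP\mathrm{Gr}\leq\dim\Hom(\cP,\cQ)\leq\len\cP\cdot\len\cQ .$$
By the second step $Z_\cP$ is open in the kernel $\Xi_\cP$ of $\Xi\to\Ext^1(\cP,\cQ)$. This gives (i).

Again by the second step, two elements of $\Xi_\cP$ induce the same tuple on $\cQ$ exactly when they have the same image in $\Ext^1(\cM,\cQ)$. So the simple tuples obtained on $\cQ$ form a family of dimension at least $\kappa(\cM,\cQ)-\kappa(\cP,\cQ)$. An isomorphism between two of them is an automorphism of the $\Lambda$-module $\cQ$, and these automorphisms form a group of dimension at most $(\len\cQ)^2$. A semisimple tuple has finitely many simple summands up to isomorphism. Therefore
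$$D\geq\kappa(\cM,\cQ)-\len\cP\cdot\len\cQ-(\len\cQ)^2 ,$$
and (ii) follows from the first step.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $X$ have sectional genus $g\geq2$ and a maximal Cohen--Macaulay sheaf. There is $c>0$ such that for every large $R$ there is a rank $r$ with $cR\leq r\leq R$ and $\dim\Mod(r)\geq cr^2$.
\end{thm}
\begin{proof}
Theorem \ref{existence} provides the sheaf $\cE_0$ required in Subsection \ref{classes}. We keep the notation introduced there; the numbers $\nu,r_0,q_1,q_2$ do not depend on $m$. Let $0\to\cP\to\cM\to\cQ\to0$ be given by Proposition \ref{criterion}. Put $\lambda_i=\rk\cQ_i/q_i$ and $\lambda=\lambda_1+\lambda_2>0$. By (\ref{length}),
$$\len\cM\cdot\len\cQ\leq4\nu m\lambda .$$
If $\lambda\leq m$, then Proposition \ref{estimate} and (\ref{choice}) give
$$\kappa(\cP,\cQ)\geq\frac1{4\nu r_0}\sum_{i\neq j}q_i(2m-\lambda_i)\lambda_j\geq\frac{q_1m\lambda}{4\nu r_0}\geq8\nu m\lambda ,$$
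which contradicts Proposition \ref{criterion}(i). So $\lambda>m$. Proposition \ref{estimate} also gives $\kappa(\cM,\cQ)\geq16\nu m\lambda$. By Proposition \ref{criterion}(ii),
$$\dim\Mod^{ss}(R')\geq12\nu m\lambda\geq m^2,\qquad\text{where }R'=\rk\cM=2\nu(q_1+q_2)m .$$
Thus $\dim\Mod^{ss}(R')\geq c_0R'^2$, with $c_0>0$ independent of $m$. Given a large $R$, we choose $m$ so that $R/2\leq R'\leq R$.

The space $\Mod^{ss}(R')$ is covered by the images of the finitely many products $\prod_i\Mod(r_i)$ with $\sum_i r_i=R'$. For one of them $\sum_i\dim\Mod(r_i)\geq c_0R'\sum_ir_i$. Hence some $r=r_i$ satisfies
$$\dim\Mod(r)\geq c_0R'r\geq c_0r^2 .$$
Comparing the first inequality with (\ref{upper}), we see that $r/R$ is bounded below by a positive constant.
\end{proof}

If $X$ is smooth, the sheaves of Theorem \ref{main} are slope stable ACM vector bundles. We close with the conjecture of Faenzi and Pons-Llopis. To prove that $X$ is strictly Ulrich wild it suffices to embed the finite dimensional representations of a Kronecker quiver with at least three arrows, exactly and fully faithfully, into Ulrich sheaves (cfr. \cite[Section 1]{FP}).

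\begin{cor}\label{wild}
Under the hypotheses of Theorem \ref{main}, $X$ is strictly Ulrich wild.
\end{cor}
\begin{proof}
Apply Proposition \ref{estimate} to $\cP=\cM$ and $\cQ=\cM_2$. Together with (\ref{choice}) and (\ref{length}) it gives
$$\dim\Ext^1(\cM_1,\cM_2)\geq q_1m^2/r_0\geq32\nu^2m^2\geq8\len\cM_1\cdot\len\cM_2 .$$
So there are factors $\cG_1$ of $\cM_1$ and $\cG_2$ of $\cM_2$ with $\dim\Ext^1(\cG_1,\cG_2)\geq8$. They are stable and not isomorphic, and we finish by the method of extensions, as in \cite{PT} and \cite{FP}.

Choose independent classes $e_1,e_2,e_3\in\Ext^1(\cG_1,\cG_2)$. To linear maps $f_1,f_2,f_3:V_1\to V_2$ attach the extension of $\cG_1\otimes V_1$ by $\cG_2\otimes V_2$ with class $\sum e_i\otimes f_i$. There are no nonzero maps between $\cG_1$ and $\cG_2$ in either direction. So a morphism between two such Ulrich sheaves is the same thing as a pair of linear maps compatible with the classes, that is, a morphism of representations.
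\end{proof}

\begin{thebibliography}{CKM13}

\bibitem[AK07]{AK}
Luis \'Alvarez-C\'onsul and Alastair King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. \textbf{168} (2007), 613--666.

\bibitem[An26a]{An1}
Cristian Anghel, \emph{Smooth counterexamples to the Eisenbud--Schreyer--Weyman Ulrich existence problem}, arXiv:2609.02718.

\bibitem[An26b]{An2}
Cristian Anghel, \emph{Polarized varieties without arithmetically Cohen--Macaulay bundles and section rings without graded maximal Cohen--Macaulay modules in characteristic zero}, arXiv:2609.15589.

\bibitem[Ar69]{Ar}
Michael Artin, \emph{On Azumaya algebras and finite dimensional representations of rings}, J. Algebra \textbf{11} (1969), 532--563.

\bibitem[BH89]{BH}
J\"orgen Backelin and J\"urgen Herzog, \emph{On Ulrich-modules over hypersurface rings}, Commutative Algebra (Berkeley, 1987), Springer, 1989, 63--68.

\bibitem[CH11]{CH}
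Marta Casanellas and Robin Hartshorne, \emph{ACM bundles on cubic surfaces}, J. Eur. Math. Soc. \textbf{13} (2011), 709--731.

\bibitem[CKM13]{CKM}
Emre Coskun, Rajesh Kulkarni, and Yusuf Mustopa, \emph{The geometry of Ulrich bundles on del Pezzo surfaces}, J. Algebra \textbf{375} (2013), 280--301.

\bibitem[DM17]{DM}
Harm Derksen and Visu Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. \textbf{310} (2017), 44--63.

\bibitem[Do92]{Do}
Stephen Donkin, \emph{Invariants of several matrices}, Invent. Math. \textbf{110} (1992), 389--401.

\bibitem[EH88]{EH}
David Eisenbud and J\"urgen Herzog, \emph{The classification of homogeneous Cohen--Macaulay rings of finite representation type}, Math. Ann. \textbf{280} (1988), 347--352.

\bibitem[ES09]{ES}
David Eisenbud and Frank-Olaf Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

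\bibitem[ESW03]{ESW}
David Eisenbud and Frank-Olaf Schreyer, with an appendix by Jerzy Weyman, \emph{Resultants and Chow forms via exterior syzygies}, J. Amer. Math. Soc. \textbf{16} (2003), 537--579.

\bibitem[Fa19]{Fa}
Daniele Faenzi, \emph{Ulrich bundles on K3 surfaces}, Algebra Number Theory \textbf{13} (2019), 1443--1454.

\bibitem[FP21]{FP}
Daniele Faenzi and Joan Pons-Llopis, \emph{The Cohen--Macaulay representation type of projective arithmetically Cohen--Macaulay varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021), Article 8.

\bibitem[Ma23]{Ma}
Linquan Ma, \emph{Lim Ulrich sequences and Lech's conjecture}, Invent. Math. \textbf{231} (2023), 407--429.

\bibitem[Pi26]{Pi}
Jagadish Pine, \emph{Existence of Ulrich bundles on polarized surfaces and weakly Ulrich bundles on polarized varieties in positive characteristic}, arXiv:2610.28456.

\bibitem[PT09]{PT}
Joan Pons-Llopis and Fabio Tonini, \emph{ACM bundles on del Pezzo surfaces}, Le Matematiche \textbf{64} (2009), 177--211.

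\bibitem[Su08]{Sun}
Xiaotao Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. \textbf{173} (2008), 427--447.

\end{thebibliography}

\end{document}
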